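\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\bW}{\mathbf W}
\newcommand{\LL}{\mathbb L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\ren}[1]{\llbracket #1\rrbracket}
\newcommand{\ceil}[1]{\lceil #1\rceil}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}

\title{The $\Phi^4_2$ measure as the limit of a Bose gas\\ in a harmonic trap}
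\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the complex $\Phi^4_2$ measure from the Gibbs state of a two-dimensional Bose gas in a harmonic trap, and more generally in any trap of power growth. Only the chemical potential is renormalised, by the same constant as for the homogeneous gas. The limiting coupling is arbitrary. At inverse temperature $\eps$, the range of the interaction may be $\eps^\alpha$ for any $0<\alpha<1$, which includes dilute gases. At weak coupling the trap can be removed as $\eps\to0$, and the limit is then the $\Phi^4_2$ measure on the plane.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

This paper concerns the high temperature limit of a Bose gas on $\R^2$ in an external potential $V$. On the bosonic Fock space over $L^2(\R^2)$, its Gibbs state is $\Gamma_\eps=e^{-H_\eps}/\Tr e^{-H_\eps}$, where
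\begin{equation}\label{eq:H}
H_\eps=\bigoplus_{n\geq0}\Big(\eps\sum_{i=1}^n\big(-\Delta_i+V(x_i)-\nu_\eps-\kappa\big)+\eps^2\sum_{i<j}w_\delta(x_i-x_j)\Big)\,.
\end{equation}
Here $\eps>0$ is the inverse temperature, $\kappa\in\R$, $\nu_\eps$ is a counterterm and $w_\delta=\delta^{-2}w(\cdot/\delta)$. The function $w$ is continuous, even, non-negative and compactly supported, with $w(0)>0$. We set $\lambda=\int w$ and take
\begin{equation}\label{eq:range}
\delta=\eps^\alpha\,,\qquad 0<\alpha<1\,.
\end{equation}
The particle density is of order $\eps^{-1}\log(1/\eps)$, so the gas is dilute when $\alpha>1/2$. The potential is continuous and satisfies, for some $A\geq1$,
\begin{equation}\label{eq:V}
1\leq V(x)\leq A(1+|x-y|)^AV(y)\,,\qquad x,y\in\R^2\,.
\end{equation}
We call $V$ a \emph{trap} if moreover $V(x)\geq c|x|^s$ for some $c,s>0$. The main example is the harmonic trap $V=1+|x|^2$.

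As $\eps\to0$, the rescaled quantum field $\sqrt\eps\,a_x$ is expected to become a classical field with formal law
\begin{equation}\label{eq:formal}
\mathrm d\mu(u)\propto\exp\Big(-\int_{\R^2}|\nabla u|^2+(V-\kappa)|u|^2+\frac\lambda2|u|^4\Big)\dd u\,.
\end{equation}
For the harmonic trap this is, up to normalisation, the equilibrium measure of the stochastic Ginzburg--Landau equation of \cite{BDF23,MM26}. Its derivation from \eqref{eq:H} has, to our knowledge, remained open. Existing derivations compare the interacting and free partition functions, so they need the total interaction to be a random variable under the free field. In the harmonic trap the Green function $G$ satisfies $G(x,y)\gtrsim1$ for $|x-y|\leq(1+|x|)^{-1}$. Hence $\iint G^4=\infty$, and the Wick-ordered interaction has infinite variance. The trapped gas must be treated as a system in infinite volume.

We renormalise both \eqref{eq:H} and \eqref{eq:formal} with the constants of the Laplacian. With $p_t(x)=(4\pi t)^{-1}e^{-|x|^2/4t}$, let
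\begin{equation}\label{eq:nu}
G^0_\eps(x)=\eps\sum_{n\geq1}e^{-n\eps}p_{n\eps}(x)\,,\qquad \rho_\eps=G_\eps^0(0)\,,\qquad \nu_\eps=\lambda\rho_\eps+\int w_\delta\,G_\eps^0\,.
\end{equation}
On the classical side, let $\mu^V$ be the circular complex Gaussian measure with covariance $(-\Delta+V)^{-1}$. Let $u_r$ be a mollification of $u$ at scale $r$, and let $c_r$ be the variance that $u_r(x)$ would have for the covariance $(1-\Delta)^{-1}$. We denote by $\ren{|u|^2}$ and $\ren{|u|^4}$ the limits as $r\to0$ of $|u_r|^2-c_r$ and $|u_r|^4-4c_r|u_r|^2+2c_r^2$. For $\Lambda_n=[-n,n)^2$ we define the probability measure
\begin{equation}\label{eq:mun}
\mathrm d\mu_n\propto\exp\Big(-\int_{\Lambda_n}\frac\lambda2\ren{|u|^4}-\kappa\ren{|u|^2}\Big)\dd\mu^V\,.
\end{equation}

\subsection{Main results}

\begin{theorem}\label{thm:trap}
Let $V$ be a trap, let $\kappa\in\R$, and assume \eqref{eq:range}. Then $\mu_n$ converges weakly to a probability measure $\mu$ on $\mathcal D'(\R^2)$, and the following holds as $\eps\to0$.
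\begin{enumerate}
\item For every $k\geq1$ and $f_1,\dots,f_k,g_1,\dots,g_k\in C_c^\infty(\R^2)$,
\begin{equation}\label{eq:rdm}
\eps^k\Tr\big(\Gamma_\eps\,a^*(g_1)\cdots a^*(g_k)a(f_k)\cdots a(f_1)\big)\longrightarrow\int\prod_{j=1}^k\langle f_j,u\rangle\overline{\langle g_j,u\rangle}\dd\mu(u)\,.
\end{equation}
\item For real $\varphi\in C_c^\infty(\R^2)$, the law of the renormalised density $\eps\sum_i\varphi(x_i)-\rho_\eps\int\varphi$ in the state $\Gamma_\eps$ converges weakly. Its limit is the limit as $n\to\infty$ of the law of $\int\varphi\ren{|u|^2}$ under $\mu_n$.
\end{enumerate}
\end{theorem}

\begin{proof}
A trap exceeds any given constant outside some ball, so Proposition \ref{prop:final} applies with $V_\eps=V$.
\end{proof}

Our estimates are uniform in the trap. They therefore also give the infinite volume theory at large mass, that is, at weak coupling.

\begin{theorem}\label{thm:plane}
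There is $m_0=m_0(w,\kappa)$ with the following property. Assume \eqref{eq:range}, let $m\geq m_0$, and let $\omega_\eps\in(0,1]$ tend to $0$ at any speed. Then the conclusions of Theorem \ref{thm:trap} hold with $V=m^2+\omega_\eps^2|x|^2$ in \eqref{eq:H} and $V=m^2$ in \eqref{eq:mun}.
\end{theorem}

\begin{proof}
For $m\geq1$ these potentials satisfy \eqref{eq:V} with $A=2$. Apply Proposition \ref{prop:final} with $m_0^2=M$ and $r_0=0$.
\end{proof}

\begin{remark}
We comment on the scope of these statements.
\begin{enumerate}
\item The constant $\nu_\eps$ does not depend on the trap. For $\alpha>1/2$, the bound $0\leq\rho_\eps-G_\eps^0(x)\lesssim|x|^2/\eps$ gives $\nu_\eps=\frac\lambda{2\pi}\log(1/\eps)+o(1)$.
\item The limit does not depend on $\alpha$, and it depends on $w$ only through $\lambda$. We do not assume $\widehat w\geq0$.
\item The convergence \eqref{eq:rdm} is local and weak. We do not prove convergence in norm or a rate, and we do not treat $\alpha\geq1$ or dimension three.
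\end{enumerate}
\end{remark}

\subsection{Strategy of proof}

The starting point is an idea of Mackowiak and Minguella \cite{MM26}, which they trace to their joint work with Ferdinand. They renormalise a singular SPDE driven by the harmonic oscillator with the constants of the Laplacian. The reason is that the Mehler kernel differs from the heat kernel by an error that gains one power of time and grows like $|x|^2$, and this growth can be absorbed by the decay that the trap provides. We use the same mechanism for the kernels of the free Bose gas. For a general potential $U$ it reads
\begin{equation}\label{eq:idea}
0\leq e^{-t}p_t(x-y)-e^{-t(-\Delta+U)}(x,y)\lesssim t^{-1}e^{-t/2}\min\big(1,tU(x)\big)\,,\qquad|x-y|\leq10\,.
\end{equation}
After summation in $t$, the constant $\nu_\eps$ misses the true Wick counterterm by $O(\log U(x))$. Meanwhile the covariance of the field near $x$ carries a negative power of $U(x)$. So the renormalised interaction in a unit square is small far from the centre of the trap, although its sum over all squares diverges.

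We exploit this smallness in Ginibre's representation of the gas by a Poisson process of Brownian loops. Long loops are rare and short loops create a dependence of finite range. This leads to a cluster expansion that converges uniformly in $\eps$. The central region, where nothing is small, enters as a local observable.

The expansion requires a stability bound that is extensive in the volume and uniform in $\eps$. By Jensen's inequality it is enough to prove it for the particle positions at one imaginary time. These form a Poisson process with intensity $|z|^2/\eps$, where $z$ is a Gaussian field. The Poisson noise has variance of order $\eps^2\delta^{-2}+\eps$ up to logarithms, which explains the condition $\alpha<1$. We remove this noise with an inequality of Janson's type, and control the Gaussian field with Talagrand's transport inequality.

\subsection{Literature}

The derivation of nonlinear Gibbs measures from quantum Gibbs states began with Lewin, Nam and Rougerie \cite{LNR15}. For an interaction of fixed range in dimensions two and three, it was achieved by the same authors \cite{LNR21} and by Fr\"ohlich, Knowles, Schlein and Sohinger \cite{FKSS22}. Both works require $(-\Delta+V)^{-1}$ to be Hilbert--Schmidt, which fails for the harmonic trap in the plane. In a trap, they pass from the bare potential to the potential of the reference Gaussian measure by solving a nonlinear counterterm problem. No such problem has to be solved here.

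The local $\Phi^4_2$ measure on the torus was first derived in \cite{FKSS25}, for ranges that shrink more slowly than every power of $\eps$. Polynomial ranges with a small exponent were reached in \cite{NZZ25,JR26,NYZ26}, and \cite{NZZ25} also derives the $\Phi^4_3$ measure. Liang \cite{Lia26} then covered every $\alpha<1/2$ on the two-dimensional torus, which stops just short of the dilute regime. The closest work to ours is that of Caraci, Knowles, Ranallo and Torres Giesteira \cite{CKRT26}. It treats a trapped two-dimensional gas under a stretched-logarithmic condition on the range, with counterterms that are diverging functions. It proves convergence of the relative partition function, and it controls the density matrices in stronger norms than we do. In infinite volume, the mean-field limit was obtained on the lattice in \cite{FKSS23}, by a cluster expansion for loops. The weakly coupled $\Phi^4_2$ theory on the plane goes back to Glimm, Jaffe and Spencer \cite{GJS74}.

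Several of our tools are classical. The loop representation is due to Ginibre \cite{Gin71}, and the description of free bosons by a Cox process to Macchi \cite{Mac75}. The latter is related to the coherent state representation used in \cite{Lia26}. Lemma \ref{lem:janson} is a Poisson version of Janson's inequality \cite{Jan90}. Our treatment of Cameron--Martin shifts in Section \ref{sec:stab} follows the variational method of Barashkov and Gubinelli \cite{BG20}.

\subsection{Notations}

Implicit constants in $\lesssim$, and constants written $C$ or $c$, depend only on $A$ and $w$. Constants written $C_*$ may also depend on $\kappa$, on the potentials, and on bounds for the supports and supremum norms of the test functions. All statements hold for $\eps$ below a threshold, which may depend on these data and on $\alpha$. Neither the constants nor the threshold depend on the sets of cells or on the time $\theta$ introduced below. We set $L=\log(1/\eps)$ and $\N=\{1,2,\dots\}$, and $\ceil t$ is the smallest element of $\eps\N$ that is at least $t$. Inner products are antilinear in the first argument.

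\smallskip
\textit{Cells.} A cell is a square $q=j+[0,1)^2$ with $j\in\Z^2$. We write $q^*$ for the closed square of side $3$ with the same centre, and $q^+$ for the $5\times5$ block of cells centred at $q$. For a set $S$ of cells, $|S|$ is its cardinality and $S^+=\bigcup_{q\in S}q^+$. We identify $S$ with the union of its cells, and call it connected if the closure of this union is connected.

\smallskip
\textit{Paths.} $P^T_{x,y}$ is the law of the Brownian bridge with generator $\Delta$ from $x$ to $y$ in time $T$. For a path $\omega$, we let $X(\omega)$ be the connected set of cells $q$ such that $\omega$ meets $q^*$. A loop is \emph{short} if its diameter is at most $1$, and \emph{long} otherwise.

\section{The loop representation}\label{sec:loop}

We prove the two theorems together. From now on, the potential in \eqref{eq:H} is a trap $V_\eps$. We assume that the $V_\eps$ satisfy \eqref{eq:V} with the same $A$, that they converge locally uniformly to $V$, and that $V_\eps(x)\geq M$ for $|x|\geq r_0$. The large constant $M=M(A,w,\kappa)$ will be fixed in Section \ref{sec:cluster}.

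We first raise the potential near the origin. Let
\[
U=V_\eps+(M+r_0-|x|)_+\,,\qquad\hat\kappa=\kappa+(M+r_0-|x|)_+\,,\qquad \mathsf a=\nu_\eps+\hat\kappa\,.
\]
Then $U\geq M$, and $U$ satisfies \eqref{eq:V} with $A+1$ in place of $A$. The one-body potential in \eqref{eq:H} is $U-\mathsf a$, and $0\leq\mathsf a\lesssim L$. Let $I$ be the finite set of cells $q$ such that $q^*$ meets the ball of radius $M+r_0$. The other cells are called \emph{outer}. We set
\[
h=-\Delta+U\,,\qquad K=e^{-\eps h}\,,\qquad G_\eps=\frac{\eps K}{1-K}\,,\qquad R_\eps(x,y)=G_\eps^0(x-y)-G_\eps(x,y)\,.
\]
Let $h_0$ be defined like $h$, with $V$ in place of $V_\eps$.

For a finite point configuration $\eta=\sum_i\delta_{x_i}$, the interaction in the cell $q$ is
\begin{equation}\label{eq:Wq}
W_q(\eta)=\frac{\eps^2}2\sum_{i\neq j}\one_q(x_i)w_\delta(x_i-x_j)-\eps\,\eta(\mathsf a\one_q)-e_q\,.
\end{equation}
The constant $e_q$ is chosen so that $W_q$ has mean zero in the free gas with one-body Hamiltonian $h$. We have $\sum_q|e_q|<\infty$, since the particle number of that gas has a finite second moment. For $f\in L^2(\R^2)$ we define measures on paths by
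\[
\LL_{x,y}=\eps\sum_{T\in\eps\N}p_T(x-y)\,e^{-\int_0^TU(\omega)}P^T_{x,y}\,,\qquad
\LL=\int\frac{\LL_{x,x}}{T(\omega)}\dd x\,,\qquad
\LL_f=\iint\overline{f(x)}f(y)\,\LL_{x,y}\dd x\dd y\,,
\]
where $T(\omega)$ is the duration of $\omega$. The measures $\LL$ and $\LL_f$ have finite total variation. Let $\mathcal L$ be a Poisson process of loops with intensity $\LL$. For a function $F$ of a finite collection of paths, we set
\[
\bE^f[F]=\sum_{k\geq0}\frac1{k!}\int\E\big[F(\mathcal L+\delta_{\omega_1}+\dots+\delta_{\omega_k})\big]\LL_f^{\otimes k}(\mathrm d\omega)\,,\qquad\bE=\bE^0\,.
\]
We call $\omega_1,\dots,\omega_k$ the open paths. Note that $|\bE^f[F]|\leq\bE^{|f|}[|F|]$.

A path of duration $n\eps$ consists of $n$ \emph{strands} of duration $\eps$. For $\theta\in[0,1)$, let $\eta_\theta$ be the configuration of all the points $\omega((j+\theta)\eps)$, $0\leq j<n$, over all paths. We put
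\[
W_S=\sum_{q\in S}W_q\,,\qquad\bW_S=\int_0^1W_S(\eta_\theta)\dd\theta\,,\qquad N(\varphi)=\eps\,\eta_{1/2}(\varphi)-\rho_\eps\int\varphi\,.
\]
The variable $\bW_q$ depends only on the paths with $q\in X(\omega)$. For a finite set of cells $\Lambda$ and for $f,\varphi\in C_c^\infty$ with $\varphi$ real, our main object is
\begin{equation}\label{eq:G}
\cG_{\eps,\Lambda}(f,\varphi)=\frac{\bE^f\big[e^{\ii N(\varphi)}e^{-\bW_\Lambda}\big]}{\bE\big[e^{-\bW_\Lambda}\big]}\,.
\end{equation}

\begin{lemma}\label{lem:ginibre}
For fixed $\eps$, the trace of $e^{-H_\eps}$ is finite and $\cG_{\eps,\Lambda_n}$ has a limit $\cG_\eps$ as $n\to\infty$. Moreover,
\begin{equation}\label{eq:gen}
\cG_\eps(f,0)=\sum_{k\geq0}\frac{\eps^k}{(k!)^2}\Tr\big(\Gamma_\eps\,a^*(f)^ka(f)^k\big)\,,
\end{equation}
and $\cG_\eps(0,\cdot)$ is the characteristic functional of the renormalised density in the state $\Gamma_\eps$.
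\end{lemma}

\begin{proof}
Let $\bW$ be the sum of $\bW_q$ over all cells. Apply the Feynman--Kac formula in each sector of Fock space and sort the permutations by cycles. This gives Ginibre's formulas \cite{Gin71}: the trace of $e^{-H_\eps}$ is a finite positive multiple of $\bE[e^{-\bW}]$, and
\[
\eps^k\Tr\big(\Gamma_\eps\,a^*(f)^ka(f)^k\big)=\frac{k!}{\bE[e^{-\bW}]}\int\E\Big[e^{-\bW(\mathcal L+\sum_i\delta_{\omega_i})}\Big]\LL_f^{\otimes k}(\mathrm d\omega)\,.
\]
By cyclicity of the trace, the particle positions in $\Gamma_\eps$ have the law of $\eta_{1/2}$ under the weight $e^{-\bW}$.

It remains to dominate $e^{-\bW_\Lambda}$. On all but finitely many cells we have $U\geq2\mathsf a$, so that $-W_q(\eta)\leq\frac\eps2\eta(U\one_q)+|e_q|$. On each remaining cell, $W_q$ is bounded below, because $w\geq0$ and $w(0)>0$ make the first term of \eqref{eq:Wq} grow quadratically in $\eta(q)$. Hence $e^{-\bW_\Lambda}$ is at most an $\eps$-dependent multiple of $\exp(\frac12\sum_\omega\int U(\omega))$. This is integrable for $\bE^{|f|}$, since the path measures built with $U/2$ are finite.
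\end{proof}

We next describe the law of $\eta_\theta$. Let $\xi$ be a circular complex white noise on $\R_+\times\R^2$, and set
\[
z=\int_0^\infty e^{-\ceil th/2}\xi(\mathrm dt)\,,\qquad u=\int_0^\infty e^{-th_0/2}\xi(\mathrm dt)\,,\qquad\ell_f=\int_0^\infty\big\langle e^{-(\ceil t-\eps)h/2}f,\xi(\mathrm dt)\big\rangle\,.
\]
The fields $z$ and $u$ have covariances $G_\eps$ and $h_0^{-1}$. Given $\xi$, let $\eta$ be a Poisson process with intensity $\eps^{-1}|z|^2\dd x$. We write $\E$ and $\|\cdot\|_r$ for the expectation and the $L^r$ norm on this probability space.

\begin{lemma}\label{lem:cox}
Under $\bE$, each $\eta_\theta$ has the law of $\eta$. For $f\in L^2$ and bounded $F$,
\begin{equation}\label{eq:cox}
\bE^f[F(\eta_{1/2})]=e^{-\eps\|f\|_{L^2}^2}\,\E\big[e^{2\re\ell_f}F(\eta)\big]\,.
\end{equation}
If $f$ is bounded with compact support, $F\geq0$ and $r\in\{4/3,2\}$, then
\begin{equation}\label{eq:dom}
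\sup_\theta\bE^{|f|}[F(\eta_\theta)]\leq C_*\|F(\eta)\|_r\,.
\end{equation}
\end{lemma}

\begin{proof}
For the first two claims it suffices to take $F(\eta)=\prod_is(x_i)$ with $0\leq s\leq1$. Put $K_s=K^{1/2}sK^{1/2}$. For every $\theta$ the loops contribute the factor
\[
\exp\Big(\sum_{n\geq1}\frac1n\Tr(K_s^n-K^n)\Big)=\frac{\det(1-K)}{\det(1-K_s)}\,.
\]
An open path with $n$ strands contributes points $x_1,\dots,x_n$ to $\eta_\theta$, with weight
\begin{equation}\label{eq:chain}
\eps\,\overline{(K^\theta f)(x_1)}\,K(x_1,x_2)\cdots K(x_{n-1},x_n)\,(K^{1-\theta}f)(x_n)\,.
\end{equation}
At $\theta=1/2$ the open paths thus contribute the factor $\exp(\eps\langle f,K_s(1-K_s)^{-1}f\rangle)$.

On the other side, $(z,\ell_f)$ has the law of $(G_\eps^{1/2}\xi',\langle b,\xi'\rangle)$, where $\xi'$ is a white noise on $\R^2$ and $b=\eps^{1/2}(1-K)^{-1/2}f$. With $B=\eps^{-1}G_\eps^{1/2}(1-s)G_\eps^{1/2}$, Gaussian integration gives
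\[
\E\big[e^{2\re\ell_f}F(\eta)\big]=\E\big[e^{2\re\langle b,\xi'\rangle-\langle\xi',B\xi'\rangle}\big]=\frac{\exp\langle b,(1+B)^{-1}b\rangle}{\det(1+B)}\,.
\]
Since $1+B=(1-K)^{-1/2}(1-K_s)(1-K)^{-1/2}$, the first two claims follow.

For \eqref{eq:dom}, let $\psi$ be $2\|f\|_{L^\infty}$ times the indicator of a ball containing a unit neighbourhood of the support of $f$. For small $\eps$ we have $|f|\leq K^{1/2}\psi$. So $K^\theta|f|$ and $K^{1-\theta}|f|$ are both at most $K^{1/2}\psi'$, where $\psi'=K^\theta\psi+K^{1-\theta}\psi$. By \eqref{eq:chain}, $\bE^{|f|}[F(\eta_\theta)]\leq\bE^{\psi'}[F(\eta_{1/2})]$. Now use \eqref{eq:cox}, H\"older's inequality and $\E|\ell_{\psi'}|^2\leq2\|\psi'\|_{L^2}^2\leq C_*$.
\end{proof}

We now state the four estimates on which the proof rests. They are proved in Sections \ref{sec:counter} to \ref{sec:limit}, in this order. Colons denote Wick ordering of $z$ or $u$ with respect to its own covariance, and $R(x)$ is the limit of $R_\eps(x,x)$, see Lemma \ref{lem:kernel}. We set
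\[
U_q=\inf_{q^*}U\,,\qquad L_q=1+\log U_q+\sup_q|\hat\kappa|\,,\qquad s_q=L_qU_q^{-1/32}\,.
\]
On outer cells $\hat\kappa=\kappa$, so $s_q$ is uniformly small there when $M$ is large.

\begin{proposition}\label{prop:size}
Uniformly in $q$, we have $\|W_q(\eta)\|_2\lesssim s_q+o(1)$ as $\eps\to0$. For fixed $q$ and $\varphi$, the following limits hold in $L^2$:
\[
W_q(\eta)\to Q_q=\frac\lambda2\int_q\wick{|u|^4}-\int_q(2\lambda R+\hat\kappa)\,\wick{|u|^2}\,,\qquad
\eps\eta(\varphi)-\rho_\eps\int\varphi\to\int\varphi\,\big(\wick{|u|^2}-R\big)\,.
\]
\end{proposition}

\begin{proposition}\label{prop:stab}
There is $C_0=C_0(A,w)\geq1$ such that the following holds if $M$ is large enough. For every finite set $S$ of cells, $\E e^{-8W_S(\eta)}\leq C_*C_0^{|S|}$. If all the cells of $S$ are outer, one can take $C_*=1$.
\end{proposition}

By Jensen's inequality in $\theta$ and Lemma \ref{lem:cox}, this implies
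\begin{equation}\label{eq:stabloop}
\bE^{|f|}\big[e^{-4\bW_S}\big]\leq\sup_\theta\bE^{|f|}\big[e^{-4W_S(\eta_\theta)}\big]\leq C_*C_0^{|S|}\,,
\end{equation}
with $C_*=1$ if $f=0$ and $S$ consists of outer cells.

\begin{proposition}\label{prop:local}
One can choose $M=M(A,w,\kappa)$ so that, for all finite $\Lambda,\Lambda'\supset\Lambda_n\supset I$ and $t\in\R$,
\[
|\cG_{\eps,\Lambda}(f,\varphi)|\leq C_*\,,\qquad|\cG_{\eps,\Lambda}(f,\varphi)-\cG_{\eps,\Lambda'}(f,\varphi)|\leq C_*e^{-cn}\,,\qquad|\cG_{\eps,\Lambda}(0,t\varphi)-1|\leq C_*|t|^{1/2}\,.
\]
\end{proposition}

\begin{proposition}\label{prop:fixed}
Fix $n$ with $\Lambda_n\supset I$. As $\eps\to0$,
\[
\cG_{\eps,\Lambda_n}(f,\varphi)\to\cG_{0,n}(f,\varphi)=\int\exp\Big(2\re\langle f,u\rangle+\ii\int\varphi\ren{|u|^2}\Big)\dd\mu_n\,.
\]
\end{proposition}

These statements combine into the general form of our result.

\begin{proposition}\label{prop:final}
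With $M$ as in Proposition \ref{prop:local}, the conclusions of Theorem \ref{thm:trap} hold with the potential $V_\eps$ in \eqref{eq:H} and the potential $V$ in \eqref{eq:mun}.
\end{proposition}

\begin{proof}
Lemma \ref{lem:ginibre} and Proposition \ref{prop:local} give $|\cG_\eps-\cG_{\eps,\Lambda_n}|\leq C_*e^{-cn}$. By Proposition \ref{prop:fixed}, the limits $\lim_n\cG_{0,n}$ and $\lim_\eps\cG_\eps$ therefore exist and are equal. Call this limit $\cG$.

The bound $\cG_{0,n}(f,0)\leq C_*$ and the invariance of $\mu_n$ under $u\mapsto e^{\ii\vartheta}u$ give $\int|\langle f,u\rangle|^2\dd\mu_n\leq C_*\|f\|_{L^\infty}^2$ for $f$ supported in a given ball. Testing against localised Fourier modes, we find that the second moment of every local $H^{-2}$ norm is bounded in $n$. So $(\mu_n)$ is tight in $H^{-3}_{\rm loc}$. The bound on $\cG_{0,n}(2f,0)$ gives uniform integrability, so every limit point has Laplace transform $\cG(\cdot,0)$. Thus $\mu_n$ converges to a measure $\mu$, which has the same phase invariance, and
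\[
\cG(tf,0)=\sum_{k\geq0}\frac{t^{2k}}{(k!)^2}\int|\langle f,u\rangle|^{2k}\dd\mu\,,\qquad t\in\R\,.
\]
By \eqref{eq:gen}, $\cG_\eps(tf,0)$ is a power series in $t$ with non-negative coefficients, and it converges to $\cG(tf,0)$ for every real $t$. By Vitali's theorem the coefficients converge. This is \eqref{eq:rdm} when all the test functions are equal, and the general case follows by polarisation. Finally, $t\mapsto\cG(0,t\varphi)$ is continuous at $0$ by Proposition \ref{prop:local}. L\'evy's continuity theorem gives the statement on the density.
\end{proof}

\section{The counterterm in a trap}\label{sec:counter}

In this section we show that the constant $\nu_\eps$ suffices, and prove Proposition \ref{prop:size}. We write $z_x=z(x)$ and $R_{xy}=R_\eps(x,y)$. For $x,y\in q^*$, Lemma \ref{lem:kernel} gives
\begin{equation}\label{eq:two}
0\leq G_\eps(x,y)\lesssim U_q^{-1/16}|x-y|^{-1/4}\,,\qquad0\leq R_{xy}\lesssim L_q\,.
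\end{equation}
We also have $G_\eps(x,y)\leq\rho_\eps\lesssim L$. Hence $|e_q|\lesssim L^2$ and $\E\|z\|^6_{L^6(q^*)}\lesssim L^3$.

We first condition on $z$. The pair term in \eqref{eq:Wq} is $\frac12\sum_{i\neq j}k(x_i,x_j)$, where
\[
k(x,y)=\tfrac12\eps^2w_\delta(x-y)\big(\one_q(x)+\one_q(y)\big)\,.
\]
The conditional mean of $W_q(\eta)$ is therefore
\begin{equation}\label{eq:mean}
\overline W_q(z)=\frac12\int_q\int w_\delta(x-y)|z_x|^2|z_y|^2\dd y\dd x-\int_q\mathsf a|z|^2-e_q\,.
\end{equation}
Let $\mathsf m=\eps^{-1}|z|^2\dd x$ and $k_x=k(x,\cdot)$. By the inequalities of Young and H\"older, with norms taken on $q^*$,
\begin{align}
\iint k^2\dd\mathsf m\dd\mathsf m+\int\mathsf m(k_x)^2\,\mathsf m(\mathrm dx)+\eps^2\int_q\mathsf a^2\dd\mathsf m
&\lesssim\eps^2\delta^{-2}\|z\|_{L^4}^4+\eps\|z\|_{L^6}^6+\eps L^2\|z\|_{L^2}^2\notag\\
&\lesssim\cE_q(z):=\eps^{\min(1/2,\,2-2\alpha)}\big(1+\|z\|_{L^6(q^*)}\big)^6\,.\label{eq:noise}
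\end{align}

\begin{proof}[Proof of Proposition \ref{prop:size}]
The conditional variance of $W_q(\eta)$ equals
\[
\int\big(\mathsf m(k_x)-\eps\mathsf a\one_q(x)\big)^2\mathsf m(\mathrm dx)+\frac12\iint k^2\dd\mathsf m\dd\mathsf m\,.
\]
By \eqref{eq:noise}, $\|W_q(\eta)-\overline W_q(z)\|_2\to0$ uniformly in $q$.

Next we Wick order \eqref{eq:mean}, which has mean zero, and substitute $G_\eps=G_\eps^0-R_\eps$ in the contractions. For $b,b'\in\R^2$, put $J(b,b')=\int_q\wick{\bar z_{x+b}z_{x+b'}}\dd x$. The definition \eqref{eq:nu} of $\nu_\eps$ gives $\overline W_q=T_1+T_2+T_3$, with
\begin{align*}
T_1&=\frac12\int_q\int w_\delta(x-y)\,\wick{|z_x|^2|z_y|^2}\dd y\dd x\,,\\
T_2&=-\frac12\int_q\int w_\delta(x-y)\Big(R_{xx}\wick{|z_y|^2}+R_{yy}\wick{|z_x|^2}+2R_{xy}\re\wick{\bar z_xz_y}\Big)\dd y\dd x-\int_q\hat\kappa\,\wick{|z|^2}\,,\\
T_3&=\frac12\int w_\delta(b)\Big(\rho_\eps\big(J(b,b)-J(0,0)\big)+2G_\eps^0(b)\re\big(J(0,b)-J(0,0)\big)\Big)\dd b\,.
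\end{align*}
Wick's formula and \eqref{eq:two} give $\|T_1\|_2+\|T_2\|_2\lesssim s_q$.

The diverging coefficients appear only in $T_3$. The variance of a quadratic form $\wick{\langle z,Bz\rangle}$ is $\Tr(G_\eps BG_\eps B^*)$, which is increasing in $G_\eps$. As operators, $G_\eps\leq h^{-1}\leq(1-\Delta)^{-1}$. So, for $|b|,|b'|\lesssim\delta$,
\[
\E|J(b,b')-J(0,0)|^2\lesssim\iint|\widehat{\one_q}(p-p')|^2\,\frac{|e^{\ii(p'\cdot b'-p\cdot b)}-1|^2}{(1+|p|)^2(1+|p'|)^2}\dd p\dd p'\lesssim\delta^{1/2}\,.
\]
Here we bounded the numerator by $C\delta^{1/2}(1+|p|)^{1/2}(1+|p'|)^{1/2}$, and used that $(1+|p|)^{-3/2}$ and $\widehat{\one_q}$ belong to $L^2(\R^2)$. Thus $\|T_3\|_2\lesssim L\delta^{1/4}$, which proves the first claim.

Now fix $q$, and expand $\E|T_1+T_2-Q_q|^2$ by Wick's formula. Each term is an integral over $q\times q$ of a product of at most four kernels, evaluated at points shifted by $O(\delta)$. Each kernel is a covariance of $z$ with $z$, of $z$ with $u$, or of $u$ with $u$. By Lemma \ref{lem:kernel}, all three converge to the kernel of $h_0^{-1}$ in $L^4_{\rm loc}(\R^2\times\R^2)$, and $R_{xy}-R(x)\to0$ locally uniformly for $|x-y|\lesssim\delta$. Translations are continuous in $L^4$, so the terms cancel in the limit. This shows that $W_q(\eta)\to Q_q$.

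The variable $\eps\eta(\varphi)-\rho_\eps\int\varphi$ has conditional mean $\int\varphi(x)(\wick{|z_x|^2}-R_{xx})\dd x$ and conditional variance $\eps\int\varphi^2|z|^2$. The same argument gives its limit.
\end{proof}

\section{Stability}\label{sec:stab}

We prove Proposition \ref{prop:stab}. Split the cells into nine classes modulo $3$. By H\"older's inequality, it suffices to bound $\E e^{-pW_S(\eta)}$ for $p=72$ and $S$ contained in one class. The squares $q^*$, $q\in S$, then have disjoint interiors, so the $W_q(\eta)$ are independent given $z$. Hence
\begin{equation}\label{eq:Phi}
\E e^{-pW_S(\eta)}=\E\exp\Big(\sum_{q\in S}\Phi_q(z)\Big)\,,\qquad\Phi_q(z)=\log\E\big[e^{-pW_q(\eta)}\,\big|\,z\big]\,.
\end{equation}
We regard $\Phi_q$ as a deterministic function on $L^6(q^*)$.

\begin{lemma}\label{lem:poisson}
There is $C_1=C_1(A,w)$ such that, for every cell $q$ and every $z\in L^6(q^*)$,
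\[
\Phi_q(z)\leq-p\overline W_q(z)+C\cE_q(z)\,,\qquad\Phi_q(z)\leq C_1L^2\,.
\]
\end{lemma}

\begin{proof}
Write $\mathcal X$ for the pair term in \eqref{eq:Wq}. Weighting a Poisson process by $e^{p\eps\eta(\mathsf a\one_q)}$ multiplies its intensity by $e^{p\eps\mathsf a\one_q}\geq1$, and $\mathcal X$ is increasing in $\eta$. Therefore
\[
\Phi_q(z)\leq pe_q+\int_q(e^{p\eps\mathsf a}-1)\dd\mathsf m+\log\E\big[e^{-p\mathcal X}\,\big|\,z\big]\,.
\]
The first bound follows from Lemma \ref{lem:janson} and \eqref{eq:noise}.

For the second, cut $q$ into equal squares of side comparable to $\delta$, so small that $w_\delta(x-y)\geq c\delta^{-2}$ for $x,y$ in the same square. The numbers $N_j$ of points in these squares are independent Poisson variables, and
\[
-pW_q(\eta)\leq CL^2+\sum_j\big(\beta N_j-\sigma N_j(N_j-1)\big)\,,\qquad\beta=C\eps L\,,\quad\sigma=c\eps^2\delta^{-2}\,.
\]
Both $\beta$ and $\sigma$ tend to $0$. For a Poisson variable $N$ of mean $m$, let $\phi(m)=\E e^{-\sigma N(N-1)}$. Lemma \ref{lem:janson} gives
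\[
\log\phi(m)\leq-\sigma m^2(1-\sigma-2\sigma m)\leq-\sigma m^2/2\qquad\text{for }m\leq m_*=(8\sigma)^{-1}\,.
\]
The function $N(N-1)$ is superadditive, so $\phi(m+m')\leq\phi(m)\phi(m')$. For $m>m_*$ we get $\phi(m)\leq\phi(m_*)^{\lfloor m/m_*\rfloor}\leq e^{-m/32}$. Changing the intensity as above, we obtain for every $m$
\[
\E e^{\beta N-\sigma N(N-1)}\leq e^{2\beta m}\phi(m)\leq e^{2\beta^2/\sigma}\leq e^{CL^2\delta^2}\,.
\]
There are $O(\delta^{-2})$ squares, and the second bound follows.
\end{proof}

The next lemma controls $\Phi_q$ under shifts of the Gaussian field. Let $\|v\|_q^2=\int_{q^*}|\nabla v|^2+U|v|^2$.

\begin{lemma}\label{lem:shift}
If $M$ is large enough, there are functions $\Psi_q\geq0$ such that, almost surely,
\[
\Phi_q(z+v)\leq\Psi_q(z)+\|v\|_q^2\qquad\text{for all }v\in H^1(q^*)\,.
\]
They satisfy $\E\Psi_q(z)\leq C$ for outer cells and $\E\Psi_q(z)\leq C_*$ for $q\in I$.
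\end{lemma}

\begin{proof}
\textit{Reduction.} If $\|v\|_q^2\geq C_1L^2$, the claim follows from Lemma \ref{lem:poisson}. We include in $\Psi_q$ the term $C_1L^2\one\{\|z\|_{L^6(q^*)}>L^2\}$, whose expectation is $O(L^{-7})$. We may then assume that $\|z\|_{L^6(q^*)}\leq L^2$ and $\|v\|_{L^6(q^*)}\lesssim\|v\|_q\lesssim L$. In particular $\cE_q(z+v)=o(1)$, and it remains to bound $\overline W_q(z+v)$ from below.

\textit{Expansion.} For $|b|\lesssim\delta$, interpolation between $L^2$ and $L^6$ gives
\[
\|v(\cdot+b)-v\|_{L^4(q)}+\|(\one_qv)(\cdot-b)-\one_qv\|_{L^2(\R^2)}\lesssim\delta^{1/4}\|v\|_q\,.
\]
By the first of these bounds, we can replace $|z_y+v_y|^2$ by $|z_y+v_x|^2$ in \eqref{eq:mean}, at the cost of $\delta^{1/4}$ times a power of $L$. We then expand in powers of $v_x$ and Wick order the coefficients. The contribution of $G_\eps^0$ to the term quadratic in $v$ cancels exactly against $\nu_\eps$. In the linear term it leaves
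\[
\re\int w_\delta(b)\big(\rho_\eps+G_\eps^0(b)\big)\int_qv_x(\bar z_{x+b}-\bar z_x)\dd x\dd b\,,
\]
which is $o(1)$ by the second bound. The result is
\begin{equation}\label{eq:expand}
\overline W_q(z+v)=\overline W_q(z)+\re\int_q\big(Y_1v+Y_2|v|^2+Y_3v^2+Y_4|v|^2v\big)-\int_q\mathsf r|v|^2+\frac\lambda2\int_q|v|^4+o(1)\,.
\end{equation}
Writing $[F]=\int w_\delta(x-y)F(x,y)\dd y$, the coefficients are
\begin{gather*}
Y_1=\Big[\wick{\bar z_x|z_y|^2}+\wick{\bar z_y|z_x|^2}-(R_{yy}+R_{xy})\bar z_x-(R_{xx}+R_{xy})\bar z_y\Big]-2\hat\kappa\bar z_x\,,\\
Y_2=\tfrac12\big[\wick{|z_x+z_y|^2}\big]\,,\qquad Y_3=[\bar z_x\bar z_y]\,,\qquad Y_4=[\bar z_x+\bar z_y]\,,\qquad\mathsf r=\hat\kappa+\tfrac12[R_{xx}+R_{yy}+2R_{xy}]\,.
\end{gather*}

\textit{The random terms.} Let $\Pi_j$ be the averaging operator over the dyadic subsquares of $q$ of side $2^{-j}$. Set
\[
\mathbf Y=\sum_{i=1}^4\sum_{j\geq0}2^{-j/2}\|\Pi_jY_i\|_{L^8(q)}\,,\qquad\mathfrak e=1+\int_q|\nabla v|^2+|v|^4\,.
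\]
Let $F$ be a monomial of degree at most three in $v$ and $\bar v$. Then $\|\nabla F\|_{L^1(q)}\lesssim\mathfrak e$ and $\|F\|_{L^{4/3}(q)}\lesssim\mathfrak e^{3/4}$. The Poincar\'e inequality in $L^1$ and interpolation give $\|(\Pi_j-\Pi_{j-1})F\|_{L^{8/7}(q)}\lesssim2^{-j/2}\mathfrak e^{7/8}$, with the convention $\Pi_{-1}=0$. Hence
\[
\Big|\int_qY_iF\Big|=\Big|\sum_{j\geq0}\int_q(\Pi_jY_i)(\Pi_j-\Pi_{j-1})F\Big|\lesssim\mathbf Y\,\mathfrak e^{7/8}\,.
\]
The mean of $|x-x'+b|^{-3/4}$ over $x,x'$ in a square of side $2^{-j}$ is $O(2^{3j/4})$, uniformly in $b$. So Wick's formula and \eqref{eq:two} give $\|\Pi_jY_i(x)\|_2\lesssim(1+s_q)2^{3j/8}$. By Gaussian hypercontractivity the same bound holds in $L^8$, and therefore $\|\mathbf Y\|_8\lesssim1+s_q$.

\textit{Conclusion.} By Young's inequality, $p$ times the second term on the right of \eqref{eq:expand} is at most
\[
C(1+\mathbf Y^8)+\int_q|\nabla v|^2+\frac{p\lambda}4\int_q|v|^4
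\]
in absolute value. Moreover $|\mathsf r|\lesssim L_q$. If $M$ is large and $q$ is outer, then $p|\mathsf r|\leq U$ on $q$ and $s_q\leq1$. If $q\in I$, then $s_q\leq C_*$ and $p|\mathsf r||v|^2\leq C_*+\frac{p\lambda}4|v|^4$. We can thus take
\[
\Psi_q(z)=C\big(1+|\overline W_q(z)|+\mathbf Y^8\big)+C_1L^2\one\{\|z\|_{L^6(q^*)}>L^2\}+C_*\one\{q\in I\}\,.
\]
Its expectation is bounded as claimed, by Proposition \ref{prop:size}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stab}]
We use Talagrand's transport inequality \cite{Tal96} in its infinite-dimensional form \cite{FU04}. For the circular Gaussian field $z$ it reads as follows. If a probability measure $\pi$ has finite entropy $\mathrm{Ent}(\pi)$ relative to the law of $z$, then there is a coupling in which $z+v$ has law $\pi$ and $\E\|G_\eps^{-1/2}v\|_{L^2}^2\leq\mathrm{Ent}(\pi)$.

Let $\Phi=\sum_{q\in S}\Phi_q$, which is bounded above by Lemma \ref{lem:poisson}. Take for $\pi$ the law of $z$ weighted by $e^\Phi$. Since $G_\eps^{-1}\geq h$, we have $\|G_\eps^{-1/2}v\|_{L^2}^2\geq\sum_{q\in S}\|v\|_q^2$. Lemma \ref{lem:shift} then gives
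\[
\log\E e^{\Phi(z)}=\int\Phi\dd\pi-\mathrm{Ent}(\pi)\leq\E\sum_{q\in S}\big(\Phi_q(z+v)-\|v\|_q^2\big)\leq C|S|+C_*|S\cap I|\,.
\]
Together with \eqref{eq:Phi}, this is the claim.
\end{proof}

\section{Cluster expansion}\label{sec:cluster}

We now prove Proposition \ref{prop:local}. A \emph{polymer} is a finite non-empty connected set of cells. Fix an absolute constant $b_0$ such that $\sum_{Y\ni q}e^{-(b_0-2)|Y|}\leq1$, where the sum runs over polymers. Given summable activities $\zeta(Y)$, let $\Xi(Y_0)$ be the sum of $\prod_i\zeta(Y_i)$ over finite families of pairwise disjoint polymers that avoid $Y_0$.

We use the theorem of Koteck\'y and Preiss \cite{KP86} in the following form. Suppose that $|\zeta(Y)|\leq e^{-b_0|Y|}$ for all $Y$. Then $\Xi(\emptyset)\neq0$ and
\begin{equation}\label{eq:KP}
\frac{\Xi(Y_0)}{\Xi(\emptyset)}=\exp\Big(-\sum_{\mathcal C\text{ meets }Y_0}\phi^{\rm T}(\mathcal C)\Big)\,,\qquad\sum_{\mathcal C\text{ meets }q}|\phi^{\rm T}(\mathcal C)|\,e^{\|\mathcal C\|}\leq1\,.
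\end{equation}
Here $\mathcal C$ runs over finite families of polymers that are connected through overlaps, and $\|\mathcal C\|$ is the sum of their sizes. The coefficient $\phi^{\rm T}(\mathcal C)$ depends only on the activities of the polymers in $\mathcal C$.

Let $D$ be a square block of cells containing $I$ and the supports of $f$ and $\varphi$. We call a function $O$ of the paths \emph{local} if it depends only on the paths with $X(\omega)\cap D\neq\emptyset$. Set $\|O\|=\bE^{|f|}[|O|^2]^{1/2}$. For a finite set $\Lambda$ of outer cells, put
\[
\langle O\rangle^f_\Lambda=\bE^f\big[Oe^{-\bW_\Lambda}\big]\big/\bE\big[e^{-\bW_\Lambda}\big]\,.
\]

\begin{lemma}\label{lem:cluster}
One can choose $M=M(A,w,\kappa)$ so that every local $O$ satisfies $|\langle O\rangle^f_\Lambda|\leq C_*\|O\|$. If $\Lambda\cap\Lambda_n=\Lambda'\cap\Lambda_n$, then $|\langle O\rangle^f_\Lambda-\langle O\rangle^f_{\Lambda'}|\leq C_*e^{-cn}\|O\|$.
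\end{lemma}

\begin{proof}
\textit{Polymer representation.} Let $g_q=e^{-\bW_q}-1$, so that $e^{-\bW_\Lambda}=\sum_{S\subset\Lambda}\prod_{q\in S}g_q$. Let $\LL'$ be the restriction of $\LL$ to long loops, and $|\LL'|$ its mass. We write the expectation over long loops as $e^{-|\LL'|}\sum_j\frac1{j!}\int\mathrm d\LL'^{\otimes j}$.

Each term of the resulting expansion of $\bE^f[Oe^{-\bW_\Lambda}]$ determines a family of sets: the set $D^+$, the blocks $q^+$ for $q\in S$, and the sets $X(\omega)$ for the long loops and open paths. Split this family into components connected through overlaps. All the open paths belong to the component of $D^+$. If $q^+$ and $q'^+$ are disjoint, no short loop meets both $q^*$ and $q'^*$. So the expectation over short loops factorises over the components, and
\begin{equation}\label{eq:polymer}
\langle O\rangle^f_\Lambda=\sum_{Y\supset D^+}\zeta^O(Y)\,\frac{\Xi(Y)}{\Xi(\emptyset)}\,.
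\end{equation}
Here $\zeta^O(Y)$ is the total weight, without the factor $e^{-|\LL'|}$, of the connected families that include $D^+$ and have union $Y$. The activity $\zeta(Y)$ is defined in the same way, with no set $D^+$, no factor $O$ and no open paths. Both depend on $\Lambda$ only through $\Lambda\cap Y$. The activities are summable, because $\Lambda$ and $|\LL'|$ are finite.

\textit{Bound on the activities.} We claim that, for a suitable $M$,
\begin{equation}\label{eq:act}
|\zeta(Y)|\leq e^{-b_0|Y|}\,,\qquad|\zeta^O(Y)|\leq C_*\|O\|e^{-b_0|Y|}\,.
\end{equation}
We treat $\zeta^O$. The argument for $\zeta$ is the special case $f=0$, $O=1$, $D=\emptyset$, in which every $C_*$ below equals $1$.

Let $t\geq1$ be a large constant. By Lemma \ref{lem:long}, for $M$ large in terms of $t$,
\begin{equation}\label{eq:rare}
\sup_q\int_{q\in X(\omega)}e^{t|X(\omega)|}\dd\LL'\leq1\,,\qquad\int e^{t|X(\omega)|}\dd\LL_{|f|}\leq C_*\,.
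\end{equation}
Let $\mathcal N$ be the random set of cells of $Y$ that lie in $D^+$, or in $X(\omega)$ for some long loop or open path. Let $\mathc A_S$ be the event that $Y\subset S^+\cup\mathcal N$. The long loops with $X(\omega)\cap Y\neq\emptyset$ have mass at most $|Y|$, and the other long loops do not affect the integrand. Restoring the Poisson normalisation, we get
\[
|\zeta^O(Y)|\leq e^{|Y|}\sum_{S\subset Y\cap\Lambda}\bE^{|f|}\Big[\one_{\mathcal A_S}|O|\prod_{q\in S}|g_q|\Big]\,.
\]
We have $|g_q|\leq(1+e^{-\bW_q})\min(1,|g_q|)$. By \eqref{eq:stabloop},
\[
\bE^{|f|}\prod_{q\in S}(1+e^{-\bW_q})^4\leq8^{|S|}\sum_{S'\subset S}\bE^{|f|}e^{-4\bW_{S'}}\leq C_*(16C_0)^{|S|}\,.
\]
H\"older's inequality with exponents $2,4,4$ then gives
\begin{equation}\label{eq:holder}
|\zeta^O(Y)|\leq C_*\|O\|\,C^{|Y|}\max_S\Big(\bE^{|f|}\Big[\one_{\mathcal A_S}\prod_{q\in S}\min(1,|g_q|)\Big]\Big)^{1/4}\,,
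\end{equation}
where $C$ does not depend on $t$ or $M$.

By \eqref{eq:rare} and the exponential formula for Poisson processes, $\bE^{|f|}e^{t|\mathcal N|}\leq C_*e^{|Y|}$. So the event $|\mathcal N|\geq|Y|/100$ contributes at most $C_*e^{(1-t/100)|Y|}$ to the last expectation. On the rest of $\mathcal A_S$ we have $25|S|\geq0.99|Y|$, hence $|S\setminus\mathcal N|\geq|Y|/50$. Then $S\setminus\mathcal N$ contains at least $|Y|/1250$ cells from one class modulo $5$. For these cells, $g_q$ equals the value $g_q^{\rm sh}$ computed from the short loops alone, and the variables $g_q^{\rm sh}$ of one class are independent. Summing over the possible sets of such cells, we bound the last expectation in \eqref{eq:holder} by
\[
C_*\Big(e^{(1-t/100)|Y|}+2^{|Y|}\gamma^{|Y|/1250}\Big)\,,\qquad\gamma=\sup_{q\text{ outer}}\bE\min(1,|g_q^{\rm sh}|)\,.
\]
Since $\min(1,|g_q|)\lesssim|\bW_q|$ and $\bE|\bW_q|\leq\|W_q(\eta)\|_2$, Proposition \ref{prop:size} gives
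\[
\gamma\lesssim\sup_{q\text{ outer}}\big(s_q+\LL'(q\in X(\omega))\big)+o(1)\,.
\]
By Lemma \ref{lem:long}, this is as small as we like for $M$ large and $\eps$ small. We choose first $t$ and then $M$, and obtain \eqref{eq:act}.

\textit{Summation.} By \eqref{eq:KP}, the ratio in \eqref{eq:polymer} has modulus at most $e^{|Y|}$. With \eqref{eq:act}, this proves the first claim. For the second, we may assume that $D^+\subset\Lambda_{n/4}$. Polymers $Y\supset D^+$ that leave $\Lambda_{n/2}$ have $|Y|\geq cn$, so they contribute at most $C_*e^{-cn}\|O\|$. For the other polymers, $\zeta^O(Y)$ is the same for $\Lambda$ and $\Lambda'$. The two sums in \eqref{eq:KP} then differ only through families with $\|\mathcal C\|\geq cn$. So the two ratios differ by at most $2|Y|e^{|Y|}e^{-cn}$, and we sum over $Y$ using \eqref{eq:act}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
For $\Lambda\supset I$ we have
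\[
\cG_{\eps,\Lambda}(f,\varphi)=\frac{\langle e^{\ii N(\varphi)}e^{-\bW_I}\rangle^f_{\Lambda\setminus I}}{\langle e^{-\bW_I}\rangle^0_{\Lambda\setminus I}}\,.
\]
Both observables are local, and their norms are at most $C_*$ by \eqref{eq:stabloop}. The functional $\langle\cdot\rangle^0_{\Lambda\setminus I}$ is the expectation for a probability measure. By Jensen's inequality, Lemma \ref{lem:cluster} and Proposition \ref{prop:size}, the denominator is at least $\exp(-\langle|\bW_I|\rangle^0_{\Lambda\setminus I})\geq e^{-C_*}$. The first two bounds now follow from Lemma \ref{lem:cluster}. For the third, apply that lemma with $f=0$ to $O=(e^{\ii tN(\varphi)}-1)e^{-\bW_I}$. We have $\bE|e^{\ii tN(\varphi)}-1|^4\leq4t^2\,\bE N(\varphi)^2\leq C_*t^2$, so $\|O\|\leq C_*|t|^{1/2}$.
\end{proof}

\section{The classical limit in a fixed volume}\label{sec:limit}

In this section $\Lambda=\Lambda_n\supset I$ is fixed, and constants $C_*$ may depend on it. We first show that the interaction is asymptotically independent of the imaginary time.

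\begin{lemma}\label{lem:time}
As $\eps\to0$, $\sup_\theta\bE^{|f|}|W_\Lambda(\eta_\theta)-W_\Lambda(\eta_{1/2})|\to0$.
\end{lemma}

\begin{proof}
Let $W'_\Lambda$ be defined like $W_\Lambda$, but with a Lipschitz profile $w'$ of integral $\lambda$, the range $\delta'=\eps^{1/7}$, and the corresponding counterterm \eqref{eq:nu}. By Proposition \ref{prop:size}, $W_\Lambda(\eta)$ and $W'_\Lambda(\eta)$ have the same limit in $L^2$. By \eqref{eq:dom}, it is therefore enough to prove the lemma for $W'_\Lambda$. The same estimate shows that $\bE^{|f|}|W'_\Lambda(\eta_\theta)|^{3/2}\leq C_*$. So we only need convergence in measure, uniformly in $\theta$.

Let $x_i$ and $x_i'$ be the positions of the $i$-th strand in $\eta_\theta$ and $\eta_{1/2}$. Consider the strands for which $x_i$ or $x_i'$ is within distance $1$ of $\Lambda$. Let $N_*$ be their number, and let $B$ be the sum of $|x_i-x_i'|+|\one_\Lambda(x_i)-\one_\Lambda(x_i')|$ over them. Since $w'$ and $\hat\kappa$ are Lipschitz,
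\begin{equation}\label{eq:move}
|W'_\Lambda(\eta_\theta)-W'_\Lambda(\eta_{1/2})|\leq C_*\big(\eps^{-3/7}\eps N_*+L\big)\,\eps B\,.
\end{equation}
Put $s=|\theta-1/2|\leq1/2$. The pairs $(x_i,x_i')$ that come from loops have intensity
\[
K^s(x,x')\sum_{j\geq1}K^{j-s}(x',x)\lesssim\eps^{-1}L\,p_{s\eps}(x-x')\,.
\]
For each $\theta'\geq0$ we have $\sum_{j\geq0}K^{j+\theta'}|f|\leq C_*\eps^{-1}$. So the pairs that come from open paths have intensity at most $C_*\eps^{-1}p_{s\eps}(x-x')$. It follows that $\bE^{|f|}[\eps N_*]\leq C_*L$ and $\bE^{|f|}[\eps B]\leq C_*L\eps^{1/2}$. Since $1/2>3/7$, Markov's inequality shows that the right side of \eqref{eq:move} tends to $0$ in measure, uniformly in $\theta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fixed}]
By Lemma \ref{lem:time}, $\bW_\Lambda-W_\Lambda(\eta_{1/2})\to0$ in $L^1(\bE^{|f|})$. By \eqref{eq:stabloop}, we may thus replace $\bW_\Lambda$ by $W_\Lambda(\eta_{1/2})$ in the numerator and in the denominator of \eqref{eq:G}, with errors $o(1)$. By \eqref{eq:cox}, the new numerator is
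\[
e^{-\eps\|f\|_{L^2}^2}\,\E\exp\Big(2\re\ell_f+\ii\Big(\eps\eta(\varphi)-\rho_\eps\int\varphi\Big)-W_\Lambda(\eta)\Big)\,.
\]
The Feynman--Kac formula and dominated convergence give $\ell_f\to\langle f,u\rangle$ in $L^2$. The other terms in the exponent converge by Proposition \ref{prop:size}, and Proposition \ref{prop:stab} gives uniform integrability. With $Q_\Lambda=\sum_{q\in\Lambda}Q_q$, we conclude that
\[
\cG_{\eps,\Lambda}(f,\varphi)\to\frac{\E\exp\big(2\re\langle f,u\rangle+\ii\int\varphi\,(\wick{|u|^2}-R)-Q_\Lambda\big)}{\E\,e^{-Q_\Lambda}}\,.
\]

It remains to identify this limit. By Lemma \ref{lem:kernel}, $\E|u_r(x)|^2=c_r-R(x)+o(1)$ locally uniformly as $r\to0$. Hence
\[
\ren{|u|^2}=\wick{|u|^2}-R\,,\qquad\ren{|u|^4}=\wick{|u|^4}-4R\,\wick{|u|^2}+2R^2\,.
\]
So $Q_\Lambda$ equals $\int_\Lambda(\frac\lambda2\ren{|u|^4}-\hat\kappa\ren{|u|^2})$ up to an additive constant. The function $\hat\kappa-\kappa$ is non-negative and supported in $\Lambda$. By Lemma \ref{lem:kernel}, the operator $(-\Delta+V)^{-1/2}(\hat\kappa-\kappa)(-\Delta+V)^{-1/2}$ is Hilbert--Schmidt. The Gaussian change of measure formula then shows that the law of $u$ has a density proportional to $\exp(-\int(\hat\kappa-\kappa)\ren{|u|^2})$ with respect to $\mu^V$. Weighting it by $e^{-Q_\Lambda}$ gives exactly $\mu_n$.
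\end{proof}

\appendix

\section{Estimates on the kernels}

\begin{lemma}\label{lem:kernel}
For $|x-y|\leq10$,
\[
0\leq G_\eps(x,y)\lesssim U(x)^{-1/16}|x-y|^{-1/4}\,,\qquad0\leq R_\eps(x,y)\lesssim1+\log U(x)\,.
\]
The kernel of $(1-\Delta)^{-1}-h_0^{-1}$ extends continuously to the diagonal. If $R(x)$ denotes its value at $(x,x)$, then $R_\eps(x_\eps,y_\eps)\to R(x)$ whenever $x_\eps,y_\eps\to x$. The kernels $\E[z_x\bar z_y]$ and $\E[z_x\bar u_y]$ converge to the kernel of $h_0^{-1}$ in $L^4_{\rm loc}(\R^2\times\R^2)$. The two bounds and the continuity statement also hold at $\eps=0$, for any continuous potential satisfying \eqref{eq:V}.
\end{lemma}

\begin{proof}
By the Feynman--Kac formula, $e^{-Th}(x,y)=p_T(x-y)\int e^{-\int_0^TU(\omega)}\dd P^T_{x,y}$. Let $\Theta=(A+1)(1+\sup_t|\omega(t)-x|)^{A+1}$. Its mean is $O((1+T)^{A+1})$, and \eqref{eq:V} gives
\[
\max\big(T,\,TU(x)/\Theta\big)\leq\int_0^TU(\omega)\leq\Theta\,TU(x)\,.
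\]
From the upper bound and $1-e^{-s}\leq\min(1,s)$ we get \eqref{eq:idea}. From the lower bound, $e^{-s/2}\lesssim s^{-1/16}$ and $p_T(x)\lesssim T^{-7/8}|x|^{-1/4}$, we get
\[
e^{-Th}(x,y)\lesssim T^{-15/16}e^{-T/4}\,U(x)^{-1/16}|x-y|^{-1/4}\,.
\]
Now $G_\eps=\int_0^\infty e^{-\ceil th}\dd t$, and $G_\eps^0$ has the same form. The right sides of both kernel bounds are non-increasing in time, so we may replace $\ceil t$ by $t$ and integrate. This proves the two estimates, also at $\eps=0$.

The potentials converge locally uniformly. So, for fixed $t$, the Feynman--Kac integrals converge as $\eps\to0$, and they are continuous in the endpoints. The bound \eqref{eq:idea} allows dominated convergence in $t$, which gives the statements on $R$. Finally, $\E[z_x\bar u_y]$ is the kernel of $\int_0^\infty e^{-\ceil th/2}e^{-th_0/2}\dd t$. Its integrand, like that of $G_\eps$, is at most $Ct^{-7/8}e^{-t}|x-y|^{-1/4}$. Since $|x-y|^{-1/4}\in L^4_{\rm loc}$, dominated convergence gives the convergence in $L^4_{\rm loc}$.
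\end{proof}

\begin{lemma}\label{lem:long}
For every $t\geq0$ there is $C_t$, depending only on $t$, such that for $M\geq C_t+1$ and $f$ bounded with compact support,
\[
\sup_q\int_{q\in X(\omega)}e^{t|X(\omega)|}\dd\LL'\leq\frac{C_t}{M-C_t}\,,\qquad\int e^{t|X(\omega)|}\dd\LL_{|f|}\leq C_tC_*\,.
\]
\end{lemma}

\begin{proof}
Let $\mathsf n(\omega)$ be the least number of unit balls that cover the range of $\omega$. Then $|X(\omega)|\lesssim\mathsf n(\omega)$. We first show that
\begin{equation}\label{eq:cover}
\int e^{t\mathsf n(\omega)}\dd P^T_{x,y}\leq C_te^{C_t(T+|x-y|)}\,.
\end{equation}
Let $B$ be a Brownian motion, $\tau_j$ the successive times at which it has moved by distance one, and $\mathsf j$ the number of these times in $[0,T]$. For $s>0$ we have $\mathbb P(\mathsf j\geq j)\leq e^{sT}(\E e^{-s\tau_1})^j$. Taking $s$ large gives $\E e^{t\mathsf j}\leq C_te^{C_tT}$. Realise the bridge as $\omega(s)=x+B_s+\frac sT(y-x-B_T)$, and note that $|B_T|\leq\mathsf j+1$. Cut $[0,T]$ at the times $\tau_j$, and also each time the linear term has moved by one more unit. This gives $O(1+\mathsf j+|x-y|)$ intervals, and $\omega$ maps each of them into a set of diameter at most $3$. So \eqref{eq:cover} holds.

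For a loop $\omega$ based at $0$, the set of $x$ with $q\in X(x+\omega)$ has area $O(\mathsf n(\omega))$. Since $U\geq M$, the Cauchy--Schwarz inequality and \eqref{eq:cover} bound the first integral by
\[
C_t\,\eps\sum_{T\in\eps\N}T^{-2}e^{-(M-C_t)T}P^T_{0,0}(\omega\text{ is long})^{1/2}\,.
\]
The probability is at most $Ce^{-c/T}$, which absorbs $T^{-2}$. This gives the first bound. The second follows from \eqref{eq:cover}, $U\geq M$ and $\int p_T=1$.
\end{proof}

\section{Lower tail of a Poisson pair sum}

\begin{lemma}\label{lem:janson}
Let $\eta=\sum_i\delta_{x_i}$ be a Poisson process with finite intensity $\mathsf m$. Let $k\geq0$ be a bounded symmetric kernel, $k_x=k(x,\cdot)$, and $\mathcal X=\frac12\sum_{i\neq j}k(x_i,x_j)$. Then
\[
\log\E e^{-\mathcal X}\leq-\frac12\iint k\dd\mathsf m\dd\mathsf m+\frac14\iint k^2\dd\mathsf m\dd\mathsf m+\frac12\int\mathsf m(k_x)^2\,\mathsf m(\mathrm dx)\,.
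\]
\end{lemma}

\begin{proof}
For $t\geq0$, let $\E_t$ be the expectation weighted by $e^{-t\mathcal X}$. The Mecke formula gives $\E_t\,\eta(g)=\int g(x)\,\E_te^{-t\eta(k_x)}\,\mathsf m(\mathrm dx)\leq\mathsf m(g)$ for $g\geq0$. Its two-point version and $e^{-s}\geq1-s$ then give
\begin{align*}
\E_t\mathcal X&=\frac12\iint k(x,y)\,\E_te^{-t(k(x,y)+\eta(k_x)+\eta(k_y))}\,\mathsf m(\mathrm dx)\,\mathsf m(\mathrm dy)\\
&\geq\frac12\iint k(x,y)\Big(1-t\big(k(x,y)+\mathsf m(k_x)+\mathsf m(k_y)\big)\Big)\,\mathsf m(\mathrm dx)\,\mathsf m(\mathrm dy)\,.
\end{align*}
Since $\log\E e^{-\mathcal X}=-\int_0^1\E_t\mathcal X\dd t$, the claim follows.
\end{proof}

\end{document}
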